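\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\eps}{\epsilon}
\newcommand{\omg}{\omega}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbC}{\mathbb C}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Growth of length and of low Sobolev norms for smooth vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how fast a two-dimensional ideal fluid can stir its own vorticity. We construct a smooth, compactly supported vorticity on $\bbR^2$ for which the mean length of the level curves, and the $H^s$ norm for every $s>0$, grow faster than any power of time along a sequence of times. For the length and for small $s$, only the rates $t$ and $t^s$ of a shear flow were known. The growth comes from iterating a winding number argument in the flow of three concentrated vortices. Infinitely many such triples are stored in one initial datum and are carried away along nested spirals.
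\end{abstract}

\maketitle

\renewcommand{\thefootnote}{}
\footnotetext{\emph{Key words:} 2D Euler, level curves, Sobolev norms, winding number, point vortices, large time behavior.
\quad\emph{2020 AMS Mathematics Subject Classification:} 76B47, 35Q31}
\renewcommand{\thefootnote}{\arabic{footnote}}

\section{Introduction}
\noindent The vorticity of an ideal fluid filling the plane obeys the Euler equation
\begin{equation}\label{eq:Euler}
\rd_t\omg+u\cdot\nb\omg=0,\qquad u=K*\omg,\qquad K(x)=\frac1{2\pi}\frac{x^\perp}{|x|^2}.
\end{equation}
Each $\omg_0\in C_c^\infty(\bbR^2)$ generates a unique global smooth solution, which depends continuously on $\omg_0$ on bounded time intervals (\cite{MB}). The $L^p$ norms of $\omg$ are conserved. The extent to which $\omg$ is stirred is measured by the Sobolev norms $W^{s,p}$ with $s>0$, and in particular by
\begin{equation}\label{eq:coarea}
\nrm{\nb\omg(t)}_{L^1}=\int_\bbR\mathrm{length}(\{\omg(t)=\lambda\})\,d\lambda .
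\end{equation}

Fast growth is known for $\nrm{\nb\omg}_{L^\infty}$. It can be double exponential in a disc (\cite{KS}), superlinear on the torus (\cite{Den}) and for compactly supported data in the plane (\cite{JYZ}), and almost exponential for finite energy data without compact support (\cite{CZ}). All these examples compress the vorticity at a hyperbolic point. This produces a front of bounded length and small width $\delta$, whose $W^{s,p}$ seminorm is of order $\delta^{1/p-s}$. The mechanism is therefore effective only for $sp>1$, and in that range exponential growth is known in a disc (\cite{Z}). The range $sp\le1$, which contains \eqref{eq:coarea} and $H^s$ with $s\le\frac12$, is of a different nature: the level curves have to become long and, for small $s$, the filaments have to occupy a substantial area. Differential rotation gives linear growth of length (\cite{Nad,CJ,DEJ}), and inviscid damping gives the rate $t^s$ in $H^s$ (\cite{BM}). Exponential growth of length can be forced by moving the boundary (\cite{Boy}). To our knowledge, it was not known whether a smooth unforced solution can stir itself faster than a shear flow does. In this paper, we show that it can, and that no polynomial bound holds for any $s>0$. Our starting point is the method by which Choi and Jeong \cite{CJ} obtained linear growth of the perimeter of a patch. Stability of a background flow controls the particles for a long time, and an arc whose ends rotate at different speeds acquires a large winding number. We find a background flow in which this step can be applied repeatedly to its own output.

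\subsection{Main result}

We write $B(x,r)$ for the open disc with center $x$ and radius $r$. All norms of positive order will be bounded from below at once through the quantity
\begin{equation*}
[\omg]_s=\sup_{x_0\in\bbR^2}\ \sup_{0<|h|\le1}\ |h|^{-s}\int_{B(x_0,1)}|\omg(x+h)-\omg(x)|\,dx,\qquad 0<s\le1 .
\end{equation*}
It is nondecreasing in $s$, and $[\omg]_s\le C_{s,p}\nrm{\omg}_{W^{s,p}}$ for every $1\le p\le\infty$ by H\"older's inequality.

The first result gives exponential growth over a long time interval, for data whose norms are only polynomially large. It allows for a small external velocity $e$. The case $e=0$ is \eqref{eq:Euler}.

\begin{theorem}[The finite time case]\label{thm:finite}
Let $0<s\le1$. For any sufficiently small $\eps>0$ there is a nonnegative $f\in C_c^\infty(B(0,5))$ satisfying
\begin{itemize}
\item $1\le\int f\le20$, and
\item $\nrm{f}_{C^k}\le C_k\eps^{-k-2}$ for all $k\ge0$,
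\end{itemize}
with the following property. Let $e$ be a smooth, bounded, divergence-free vector field with $\int_0^{\eps^{-1/4}}\nrm{e(t)}_{C^1(B(0,1/\eps))}\,dt\le\eps^4$, and let $\omg$ be a smooth solution of $\rd_t\omg+(K*\omg+e)\cdot\nb\omg=0$ with $\omg(0)=f$. Then
\begin{equation*}
[\omg(t)]_s\ge\exp(c_s\eps^{-1/4})\quad\mbox{for some}\quad t\in[0,\eps^{-1/4}].
\end{equation*}
Here $c_s>0$ depends only on $s$, and $C_k$ depends only on $k$.
\end{theorem}

The second result, which is the main one, concerns a single solution.

\begin{theorem}[The infinite time case]\label{thm:infinite}
Let $\Lambda:[0,\infty)\to[1,\infty)$ be nondecreasing, with $\log\Lambda(t)/\log t\to0$ as $t\to\infty$. There exist $\omg_0\in C_c^\infty(\bbR^2)$ and times $t_n\to\infty$ such that the solution of \eqref{eq:Euler} satisfies
\begin{equation*}
\lim_{n\to\infty}\frac{\log\,[\omg(t_n)]_s}{\Lambda(t_n)}=\infty\quad\mbox{for all}\quad 0<s\le1 .
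\end{equation*}
\end{theorem}

\begin{remark}
With $\Lambda(t)=\log(3+t)$, the length \eqref{eq:coarea} and every norm $\nrm{\omg(t_n)}_{W^{s,p}}$ with $s>0$ eventually exceed any power of $t_n$. One may also take, for instance, $\Lambda(t)=\exp\sqrt{\log(1+t)}$.
\end{remark}

\begin{remark}
We obtain growth only along a sequence of times, and we do not reach an exponential rate. The datum changes sign and has nonzero total circulation. The proof of Theorem \ref{thm:infinite} needs the whole plane and says nothing about the torus.
\end{remark}

Theorems \ref{thm:finite} and \ref{thm:infinite} are proved in Sections \ref{sec:finite} and \ref{sec:infinite}. In Section \ref{sec:finite}, three vortices rest alternately near two collinear equilibria. During one rest the fluid twists around the first and third vortices, and during the next it twists around the second and third. An arc wound around one pair must cross the annulus surrounding the other, so every rest multiplies the number of crossing arcs. This is the mechanism of linked twist maps (\cite{Dev}). For earlier work on chaotic advection by point vortices, see \cite{Zig,BSA}. In Section \ref{sec:infinite} we combine infinitely many copies of Theorem \ref{thm:finite} with decreasing amplitudes. Chen and Zhang \cite{CZ} combine finite time examples by placing them far apart at the start. To keep the support compact, we let the flow separate them along self-similar spirals. Euler solutions following one such spiral were constructed by Zbarsky \cite{Zb}; see also \cite{DDMP}.

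For an arc $\gamma:[0,1]\to\bbR^2\setminus\{x\}$, let $N_x[\gamma]$ be the total change of the argument of $\gamma-x$, divided by $2\pi$. Suppose that $\gamma_t$ is carried by a flow and avoids a moving point $x(t)$. Let $\Theta_x(y)$ be the real number of turns around $x(\cdot)$ made up to time $t$ by the particle starting at $y$. We shall use the identity from \cite{CJ}
\begin{equation}\label{eq:wind}
N_{x(t)}[\gamma_t]-N_{x(0)}[\gamma_0]=\Theta_x(\gamma_0(1))-\Theta_x(\gamma_0(0)),
\end{equation}
which follows by lifting the argument to the rectangle $[0,t]\times[0,1]$.

\section{The finite time case}\label{sec:finite}

\subsection{Three point vortices}\label{sub:three}

We identify $\bbR^2$ with $\bbC$, so that $K(z)=i/(2\pi\bar z)$. Point vortices $z_j$ of circulations $2\pi g_j$, with $(g_1,g_2,g_3)=(1,1,g)$ and $g>0$, and a fluid particle $z$ move according to
\begin{equation}\label{eq:pv}
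\dot z_j=\sum_{k\ne j}\frac{ig_k}{\bar z_j-\bar z_k},\qquad \dot z=\sum_k\frac{ig_k}{\bar z-\bar z_k}.
\end{equation}
We write $z_1=z_0+a$, $z_2=z_0-a$, $z_3=z_0+a\zeta$ and $z=z_0+aX$. In the coordinate $X$ the vortices are at $1$, $-1$ and $\zeta$, and
\begin{equation*}
\dot z_0=-\frac{ig}{\bar a}\,\frac{\bar\zeta}{\bar\zeta^2-1},\qquad \dot a=\frac i{\bar a}\Big(\frac12-\frac g{\bar\zeta^2-1}\Big).
\end{equation*}
Since we shall pull arcs back from the final time, we use a time $\tau$ running \emph{backward}, defined by $d\tau=-|a|^{-2}dt$. With a prime for $d/d\tau$, \eqref{eq:pv} gives
\begin{equation}\label{eq:red}
\zeta'=-iG\,\rd_{\bar\zeta}F,\qquad X'=-U(\zeta,X),
\end{equation}
where
\begin{gather*}
G=2+g+g|\zeta|^2,\qquad F=\log|\zeta^2-1|-\Big(1+\frac1{2g}\Big)\log G,\\
U=i\Big(\frac{2\bar X}{\bar X^2-1}+\frac g{\bar X-\bar\zeta}+\frac{g(\bar\zeta+X)}{\bar\zeta^2-1}-\frac X2\Big).
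\end{gather*}
The quantities
\begin{equation}\label{eq:integrals}
F(\zeta),\qquad |a|^2G(\zeta),\qquad g_1z_1+g_2z_2+g_3z_3
\end{equation}
are conserved; the second is a multiple of the angular impulse about the center of vorticity. Exchanging the labels of $z_1$ and $z_2$ gives the symmetry $(\zeta,X)\mapsto(-\zeta,-X)$ of \eqref{eq:red}.

Let $\zeta_*=\sqrt{5+4g}$. This is an equilibrium of the first equation in \eqref{eq:red}, and $U(\zeta_*,\cdot)=\nb^\perp\Psi$ with
\begin{equation*}
\Psi(X)=\log|X^2-1|+g\log|X-\zeta_*|-\frac{2+g}{8+8g}|X|^2+\frac{g\zeta_*}{4+4g}\Re X .
\end{equation*}

\begin{lemma}\label{lem:annulus}
For some $g\in(0.9,1.1)$ there is a compact annulus $A\subset B(1,3)\cap\{\Re X>-1\}$, smoothly foliated by regular closed streamlines $\Gamma_h\subset\{\Psi=h\}$, $h_0\le h\le h_3$, such that
\begin{itemize}
\item every $\Gamma_h$ encloses the segment $[1,\zeta_*]$, and
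\item the periods of $\Gamma_{h_1}$ and $\Gamma_{h_2}$ are different for some $h_0<h_1<h_2<h_3$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $B=B(1,3)$. On the intervals $(-1,1)$ and $(1,\zeta_*)$ the function $\Psi$ is strictly concave. Its maximum points there, $x_-$ and $x_+$, are stagnation points. For $g=1$ and $Y=X-1$ we have
$\Psi-\frac3{16}=\log|Y(Y^2-4)|-\frac3{16}|Y|^2$. Hence $x_\pm=1\pm y_0$ with $y_0^2=6-\sqrt{76/3}\in(0.9,1)$, and
\begin{equation*}
\Psi(x_+)-\tfrac3{16}=\Psi(x_-)-\tfrac3{16}<\log3.1-0.16<1<\log15-\tfrac{27}{16}\le\min_{\rd B}\Psi-\tfrac3{16}.
\end{equation*}
The derivative of $\Psi(x_+)-\Psi(x_-)$ with respect to $g$ at $g=1$ is
\begin{equation*}
\log\frac{2-y_0}{2+y_0}+\frac{4y_0}{3(4-y_0^2)}+\frac{2y_0}3 .
\end{equation*}
It is nonzero, because the logarithm of a positive algebraic number other than $1$ is transcendental (Hermite--Lindemann). We can therefore fix $g$ close to $1$ with $\Psi(x_+)<\Psi(x_-)<\min_{\rd B}\Psi$.

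On a vertical line, $\Psi$ is a concave function of $(\Im X)^2$. So on the vertical chord of $B$ through $x_\pm$ we have $\Psi>\Psi(x_\pm)$, except at $x_\pm$ itself. For $\Psi(x_+)<h<\Psi(x_-)$, the component of $\{\Psi<h\}$ containing $[1,\zeta_*]$ is thus compactly contained in $B\cap\{\Re X>x_-\}$. Let $\Gamma_h$ be its outer boundary. Since $\nb\Psi$ is rational, the critical set is semialgebraic and $\Psi$ has finitely many critical values. Hence the $\Gamma_h$ form a smooth family of regular closed streamlines for $h$ slightly above $\Psi(x_+)$. Each of them has diameter at least $1$ and meets the chord through $x_+$, at points which tend to the stagnation point $x_+$ as $h\downarrow\Psi(x_+)$. The period therefore tends to infinity, and so it is not constant.
\end{proof}

We fix $g$ and $A$, and let $A'\subset A$ be the closed annulus between $\Gamma_{h_1}$ and $\Gamma_{h_2}$.

Next we describe the motion of $\zeta$. With $\varrho=|\zeta|^2>1$, the radial derivative of $F$ satisfies
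\begin{equation*}
\rd_\varrho F\le\frac1{\varrho-1}-\frac{g+1/2}{G}=\frac{\zeta_*^2-\varrho}{2(\varrho-1)G},
\end{equation*}
with equality on the real axis. On the circle $|\zeta|=\zeta_*$, the function $F$ has its minimum $F_*$ exactly at $\pm\zeta_*$, and this minimum is nondegenerate. Also $F(\bar\zeta)=F(\zeta)$, and $F\to-\infty$ at infinity. It follows that $\pm\zeta_*$ are hyperbolic saddles. Moreover, for $E<F_*$ the set $\mathcal C_E=\{F=E,\ |\zeta|>\zeta_*\}$ is a periodic orbit, symmetric about the origin, on which $\arg\zeta$ has nonzero derivative. As $E\uparrow F_*$, it converges to the cycle formed by $\pm\zeta_*$ and two heteroclinic orbits.

Given a small $\delta>0$ and $E$ close to $F_*$, we divide half a period of $\mathcal C_E$ into two phases. The \emph{rest} is the passage through $B(\zeta_*,\delta)$. Its duration $S$ tends to infinity as $E\uparrow F_*$. The \emph{transit} is the subsequent passage from $\rd B(\zeta_*,\delta)$ to $\rd B(-\zeta_*,\delta)$, and its duration stays bounded. After each transit we exchange the labels of $z_1$ and $z_2$, so that the next rest again takes place near $\zeta_*$. We take $\delta$ so small that $\Gamma_{h_0}$ encloses $[1,\zeta]$ whenever $|\zeta-\zeta_*|\le2\delta$.

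\begin{proposition}\label{prop:phases}
There are $\delta,c,C>0$ such that the following holds for all $E$ close to $F_*$.
\begin{enumerate}
\item[(i)] A particle which is in $A'$ at the start of the rest stays in the interior of $A$ during the rest. Over the rest, $|\Theta_1(x)-\Theta_1(y)|>cS$ for all $x\in\Gamma_{h_1}$ and $y\in\Gamma_{h_2}$, and the derivative of the flow map has norm at most $CS$ on $A'$.
\item[(ii)] A particle which is in $A$ at the start of the transit stays at distance between $c$ and $C$ from each of $1,-1,\zeta$ during the transit. Its numbers of turns around these points, and the derivative of the flow map, are bounded by $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Parametrize the rest by $\tau\in[0,S]$. Since $\zeta_*$ is a hyperbolic saddle,
\begin{equation*}
p(\tau):=|\zeta(\tau)-\zeta_*|\le C\delta\big(e^{-c\tau}+e^{-c(S-\tau)}\big),
\end{equation*}
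with constants independent of $\delta$ and $E$. On $A$ we use the coordinates $h=\Psi$ and $\phi\in\bbR/\mathbb Z$, where $\phi$ is the counterclockwise angle proportional to travel time along $\Gamma_h$. Then
\begin{equation*}
h'=O(p),\qquad\phi'=\Omega(h)+O(p),
\end{equation*}
where the errors are bounded in $C^1(A)$ and $\Omega(h_1)\ne\Omega(h_2)$. Thus $h$ changes by $O(\delta)$. For small $\delta$ the particle stays in the interior of $A$, and the increments of $\phi$ for $x$ and $y$ differ by at least $\frac12|\Omega(h_1)-\Omega(h_2)|S-C$. The increment of $\phi$ differs from $\Theta_1$ by a bounded amount. This proves the first two claims of (i).

Let $v$ and $w$ be the absolute values of the $\phi$ and $h$ components of a tangent vector of initial length one. They satisfy $v'\le C_0(w+pv)$ and $w'\le C_0p(v+w)$, with $C_0\ge1$. The first inequality gives $v(\tau)\le C(1+\tau)(1+\sup_{[0,\tau]}w)$. Since $\int_0^{S/2}(1+\tau)p\le C$, Gronwall's inequality yields $w\le C$ and $v\le CS$ on $[0,S/2]$. On $[S/2,S]$, the quantity $Y=v+C_0(1+S-\tau)w$ obeys $Y'\le C(1+S-\tau)pY$. Hence $Y(S)\le CY(S/2)\le CS$, which completes (i).

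During the transit, $\zeta$ stays in a fixed compact set not containing $\pm1$. If $X_j$ is one of $1,-1,\zeta$, then $(X-X_j)'=-ig_j/(\bar X-\bar X_j)+O(|X-X_j|)$ near $X_j$, and the first term is orthogonal to $X-X_j$. So $|X-X_j|$ decreases at most exponentially. Likewise $|X|$ grows at most exponentially. As the duration is bounded, (ii) follows.
\end{proof}

\subsection{Stability of a concentrated vortex}

The next lemma is used in both theorems. Its ideas are not new. Confinement through high moments goes back to \cite{Mar,ISG}, and Zbarsky \cite{Zb} used the fast rotation of a vortex to average out an external strain. The corrected distance $\rho$ and the use of the energy defect below are as in Meyer \cite{Me}. We give a proof because we need a general external field.

Let $w\ge0$ be smooth and compactly supported, with $\int w=1$ and $M=\nrm{w}_{L^\infty}$. Suppose that on $[0,T]$
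\begin{equation*}
\rd_tw+(K*w+\nb^\perp V+e)\cdot\nb w=0,
\end{equation*}
where $V$ and $e$ are smooth and $e$ is divergence-free. Let $w^*$ be the symmetric decreasing rearrangement of $w$, and set
\begin{gather*}
z(t)=\int xw\,dx,\qquad R(t)=\max_{\operatorname{supp}w}|x-z|,\qquad J_p(t)=\int|x-z|^pw\,dx,\\
D(t)=\iint\log|x-y|\,\big(w(x)w(y)-w^*(x)w^*(y)\big)\,dxdy .
\end{gather*}
Let $\sigma(t),\nu(t),\iota(t)$ be such that, on the disc $B(z(t),R(t))$,
\begin{equation*}
|\nb^2V|\le\sigma,\qquad|\rd_t\nb^2V|+|\dot z||\nb^3V|\le\nu,\qquad|e|\le\iota .
\end{equation*}

\begin{lemma}\label{lem:conf}
Let $r_0\ge R(0)$, and assume that
\begin{equation}\label{eq:H}
\sup_{[0,T]}\sigma R^2\le1,\qquad\int_0^T\nu R^2\le1,\qquad\int_0^T\iota\le r_0 .
\end{equation}
Then the following hold on $[0,T]$.
\begin{enumerate}
\item[(a)] We have $D(t)\le D(0)+C\big(\sup\sigma J_2+\int_0^T\nu J_2+M^{1/2}\int_0^T\iota\big)$, and for every $r>2r_0$,
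\begin{equation*}
J_1^2\le2r^2+\frac{4D}{\log(r/2r_0)}J_2 .
\end{equation*}
\item[(b)] If $J_1^2\le\mu(r_1^2+J_2)$ on $[0,T]$ for some constants $\mu>0$ and $r_1\ge r_0$, then $J_2(t)\le Cr_1^2\exp(C\mu\int_0^t\sigma)$.
\item[(c)] Let $L^3=r_0^3+\int_0^tJ_1$. For every $p\ge3$, we have $R(t)\le C_pL(1+tM^{1/2}/L)^{2/p}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We move the origin to $z(t)$ and put $W(t,x)=V(t,z+x)-V(t,z)-\nb V(t,z)\cdot x$. For $|x|\le R$ we have $|\nb^jW|\le\sigma|x|^{2-j}$, $j=0,1,2$, and $|\rd_tW|\le\nu|x|^2$. In this frame the velocity is $K*w+\nb^\perp W-\bar v+\tilde e$, where $\bar v=\int w\nb^\perp W$ and $\tilde e=e-\int we$. Note that $|\bar v|\le\sigma J_1$ and $|\tilde e|\le2\iota$.

\medskip\noindent(a) Let $\psi=\frac1{2\pi}\log|\cdot|*w$. Then
\begin{equation*}
\frac d{dt}\Big(\frac D{4\pi}+\int Ww\Big)=\int w\,\rd_tW+\int w\,(\tilde e-\bar v)\cdot\nb(\psi+W).
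\end{equation*}
The terms with $\bar v$ vanish, since $\int w\nb\psi=0$ and $\bar v\perp\int w\nb W$. The standard bound
\begin{equation}\label{eq:L1Linf}
\nrm{|K|*|f|}_{L^\infty}\le C\nrm f_{L^1}^{1/2}\nrm f_{L^\infty}^{1/2}
\end{equation}
gives $|\nb\psi|\le CM^{1/2}$, and $|\nb W|\le1/R\le(\pi M)^{1/2}$. This proves the estimate for $D$.

Now write $\log|x|=\log2r_0-\log_+(2r_0/|x|)+\log_+(|x|/2r_0)$. By Riesz's inequality (\cite[Theorem 3.7]{LL}), $\iint k(x-y)w(x)w(y)$ does not decrease when $w$ is replaced by $w^*$, for any radially nonincreasing $k\ge0$. We apply this to $k=\log_+(2r_0/|x|)$. Since $w^*$ vanishes outside $B(0,r_0)$, we get $\iint\log_+(|x-y|/2r_0)w(x)w(y)\le D$. Hence the pairs with $|x-y|>r$ have total weight at most $D/\log(r/2r_0)$. By the Cauchy--Schwarz inequality,
\begin{equation*}
J_1\le\iint|x-y|w(x)w(y)\le r+\Big(\frac{2J_2D}{\log(r/2r_0)}\Big)^{1/2}.
\end{equation*}

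\medskip\noindent(b) Let $\rho=|x|e^{2\pi W}$. It is comparable to $|x|$, and $(K+\nb^\perp W)\cdot\nb\rho=0$. For $\varphi=\rho^p$ and $I_p=\int\varphi w$, symmetrization therefore gives
\begin{gather*}
\dot I_p=\int\big(\rd_t\varphi+(\tilde e-\bar v)\cdot\nb\varphi\big)w+\frac12\iint Q_\varphi(x,y)w(x)w(y),\\
Q_\varphi=(\nb\varphi(x)-\nb\varphi(y))\cdot K(x-y)-\nb\varphi(x)\cdot K(x)-\nb\varphi(y)\cdot K(y).
\end{gather*}
Suppose a function $\varphi$ satisfies $|\nb^j\varphi|\le b|x|^{q-j}$ for $j=1,2$, with $q\ge3$. Then
\begin{equation*}
|Q_\varphi|\le C_qb|x|^{q-3}|y|\quad\mbox{for}\quad|y|\le|x|\le R .
\end{equation*}
For $|y|\ge|x|/2$ this follows from the bounds on $\nb\varphi$ and $\nb^2\varphi$. For $|y|<|x|/2$ we use $|K(x-y)-K(x)|\le C|y|/|x|^2$. The estimate applies to $\rho^p$ with $q=p\ge3$ and $b=C_p$. It also applies to $\rho^2-|x|^2$ with $q=4$ and $b=C\sigma$, while $Q_{|x|^2}=0$. Using $\sigma J_{p-1}\le J_{p-3}$, we obtain
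\begin{equation}\label{eq:moments}
\dot I_2\le C(\nu R^2I_2+\sigma J_1^2+\iota J_1),\qquad\dot I_p\le C_p(\nu R^2I_p+J_1J_{p-3}+\iota J_{p-1}).
\end{equation}
Since $r_1J_1\le r_1^2+J_2$, Gronwall's inequality for $r_1^2+I_2$ gives (b).

\medskip\noindent(c) Fix $t$, and with it $L$. We have $L^jJ_{p-j}\le L^p+J_p$ for $j=1,3$. So \eqref{eq:moments} and Gronwall's inequality give $J_p\le C_pL^p$ on $[0,t]$. Splitting the convolution at $|y|=|x|/2$ and using \eqref{eq:L1Linf},
\begin{equation*}
|K*w(x)-K(x)|\le CJ_1|x|^{-2}+C_pM^{1/2}(L/|x|)^{p/2}.
\end{equation*}
Also $|\bar v|\le J_1|x|^{-2}$ on the support. Consider a particle of the support with $|x|\ge L_*:=L(1+tM^{1/2}/L)^{2/p}$. Along its trajectory,
\begin{equation*}
\dot\rho=\rd_t\rho+(K*w-K-\bar v+\tilde e)\cdot\nb\rho\le C_p\big(\nu R^2\rho+J_1L^{-2}+L/t+\iota\big).
\end{equation*}
The last three terms have integral at most $3L$ over $[0,t]$. Integrating from the last time at which $|x|\le L_*$, we get $\rho\le C_pL_*$.
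\end{proof}

A vortex of one sign and any mass $\Gamma\ne0$ is reduced to this setting by rescaling time and, if needed, reflecting. Below, $|\Gamma|$ is bounded above and below and the first two quantities in \eqref{eq:H} are small, so this affects only the constants. To estimate $\nu$ we shall use one more consequence of the antisymmetry of $K$. If such a vortex $w$ is transported by $K*w+v$, then
\begin{equation}\label{eq:dt}
\Big|\frac d{dt}\int kw\Big|\le C\Gamma^2\sup|\nb^2k|+|\Gamma|\sup|\nb k|\sup|v|
\end{equation}
for smooth $k=k(y)$, the suprema being taken over $B(z,R)$.

\subsection{Proof of Theorem \ref{thm:finite}}

Fix $E$ close to $F_*$; it will be chosen in terms of $s$. Throughout, $\eps$ is small depending on $E$, and $o(1)$ refers to $\eps\to0$. Let $\zeta_0\in\mathcal C_E$ be the point at which the rest ends in the time $\tau$.

Let $A_\pm=A\cap\{\Re X=1,\ \pm\Im X>0\}$. Fix a small $d_1>0$ such that the closed $d_1$-neighborhoods of $A_+$ and $A_-$ are disjoint from each other, from $\pm1$ and from $B(\zeta_*,2\delta)$. Fix a nonnegative $\chi\in C_c^\infty(B(0,5))$ equal to $1$ on the first neighborhood and to $0$ on the second. With a radially nonincreasing $f_0\in C_c^\infty(B(0,1))$ of integral $2\pi$, we define
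\begin{equation*}
f(x)=\eps^{-2}\Big(f_0\big(\tfrac{x-1}\eps\big)+f_0\big(\tfrac{x+1}\eps\big)+gf_0\big(\tfrac{x-\zeta_0}\eps\big)\Big)+\eps^4\chi(x).
\end{equation*}
This function satisfies the two listed conditions. The four terms are transported by the flow. We call the first three the \emph{cores}, denote their centers of mass by $z_j(t)$, and define $z_0,a,\zeta,X,\tau$ from these as before. The fourth term has $L^1$ and $L^\infty$ norms $O(\eps^4)$. So its velocity $u_\chi$ is bounded and log-Lipschitz with constant $C\eps^4$, and in particular
\begin{equation}\label{eq:marker}
|u_\chi|\le C\eps^4,\qquad|u_\chi(x)-u_\chi(y)|\le C\eps^3\big(|x-y|+e^{-1/\eps}\big).
\end{equation}
We put $\iota(t)=C\eps^4+\nrm{e(t)}_{C^1(B(0,1/\eps))}$.

\begin{lemma}\label{lem:stab}
For $0\le t\le\eps^{-1/4}$, each core satisfies $R\le\eps^{1/6}$ and $J_1\le C\eps$, and the quantities \eqref{eq:integrals} stay within $\eps^{1/2}$ of their initial values.
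\end{lemma}

\begin{proof}
Suppose that on $[0,T]$, with $T\le\eps^{-1/4}$, the claims on $R$ and \eqref{eq:integrals} hold and $J_2\le\eps^{3/2}$ for each core. We improve these three bounds, and the lemma then follows by continuity.

On $[0,T]$ the point $\zeta$ stays within $o(1)$ of $\mathcal C_E$, so the centers are bounded and uniformly separated. We apply Lemma \ref{lem:conf} to one core, with $r_0=\eps$, with $V$ the stream function of the other two, and with $e+u_\chi$ in the role of $e$. By \eqref{eq:dt} we may take $\sigma=C$ and $\nu=C(1+\iota)$. The quantities in \eqref{eq:H} are $O(\eps^{1/3})$, $O(\eps^{1/12})$ and $O(\eps^{15/4})$.

Since $D(0)=0$ and $M\le C\eps^{-2}$, part (a) gives $D\le C\eps^{5/4}$. With $r=6\eps$ it then gives $J_1\le C\eps$. Part (b), with $\mu=\eps^{1/4}$ and $r_1^2=C\eps^{7/4}$, gives $J_2\le C\eps^{7/4}$. In part (c) we have $\eps\le L\le C\eps^{1/4}$, and $p=90$ gives $R\le C\eps^{1/5}$. Finally, $J_1\le C\eps$ implies that the centers solve \eqref{eq:pv} up to errors $O(\eps+\iota)$. So the quantities \eqref{eq:integrals} change by $O(\eps^{3/4})$.
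\end{proof}

It follows that $\zeta$ and the coordinate $X$ of a fluid particle solve \eqref{eq:red} up to errors $O(\eps+\iota)$, as long as $X$ remains bounded and away from $1,-1,\zeta$. Apart from the contribution of $u_\chi$, the error in the second equation is also $O(\eps+\iota)$ in $C^1$.

We cut the time axis at the first instants at which the lifted argument of $\zeta$ reaches the values that separate the phases of $\mathcal C_E$. This gives a time $t_*\le\eps^{-1/4}$ such that $[0,t_*]$ consists of $n$ rests separated by $n-1$ transits, where $n$ is comparable to $\eps^{-1/4}$ with constants depending on $E$. On each phase, $\zeta$ and the duration are within $o(1)$ of the exact ones. From now on the words ``start'', ``end'' and ``image'' refer to the time $\tau$, which runs from $t=t_*$ to $t=0$.

By Gronwall's inequality on each phase, the particles considered in Proposition \ref{prop:phases} stay within $o(1)$ of the exact ones. Hence the statements there on positions and numbers of turns hold for our flow, after adjusting $c$ and $C$ by a factor of $2$. Next, let $Y$ be the difference between such a particle and a nearby one. By \eqref{eq:marker}, $Y$ solves the linearization of \eqref{eq:red} along the exact trajectory, up to an error $b(\tau)(|Y|+e^{-1/\eps})$, where $\int b\,d\tau\to0$ as $\eps+\sup|Y|\to0$. So there are $C_1\ge1$, independent of $E$, and $d_2=d_2(E)>0$ such that
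\begin{equation}\label{eq:lip}
|Y_{\rm end}|\le C_1S\max\{|Y_{\rm start}|,e^{-1/\eps}\}\quad\mbox{if}\quad|Y_{\rm start}|\le d_2 .
\end{equation}
This holds over a rest, or over a rest and the following transit, provided one of the two particles starts in $A'$.

\begin{lemma}\label{lem:mult}
There are constants $N_*\ge N_0\ge1$ and $c_1>0$, independent of $E$, with the following properties. Call an arc \emph{crossing} if it lies in $A'$, joins $\Gamma_{h_1}$ and $\Gamma_{h_2}$, and each of its subarcs $\gamma$ has $|N_1[\gamma]|\le N_0$. Call an arc $\gamma$ \emph{wound} if it lies in $A$ and $|N_1[\gamma]|\ge N_*$.
\begin{enumerate}
\item[(i)] A wound arc has a subarc whose image after a transit is crossing.
\item[(ii)] A crossing arc has $m=\lceil c_1S\rceil$ nonoverlapping subarcs whose images after a rest are wound.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $|\zeta-\zeta_*|\le2\delta$ and $h_0\le h\le h_3$. An arc $\gamma$ lying on or outside $\Gamma_h$ avoids $[1,\zeta]$, so $(X-1)/(X-\zeta)$ avoids the negative axis along it. An arc lying on or inside $\Gamma_h$ is contained in $\{\Re X>-1\}$. Thus
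\begin{equation}\label{eq:inout}
|N_1[\gamma]-N_\zeta[\gamma]|\le1\ \mbox{ on or outside }\Gamma_h,\qquad|N_{-1}[\gamma]|\le1\ \mbox{ on or inside }\Gamma_h .
\end{equation}
Both inequalities hold for any arc $\gamma$ in $A$. Let $\tilde\gamma$ be its image after the transit, and recall that the relabeling exchanges $1$ and $-1$. By \eqref{eq:wind} and Proposition \ref{prop:phases}(ii), there is $N_0\ge1$ such that
\begin{equation*}
|N_1[\tilde\gamma]|\le N_0,\qquad|N_{-1}[\tilde\gamma]-N_1[\gamma]|\le N_0,\qquad|N_\zeta[\tilde\gamma]-N_1[\gamma]|\le N_0 .
\end{equation*}
The first bound applies equally to every subarc of $\tilde\gamma$. Take $N_*=2N_0+2$. If $\gamma$ is wound, then $\tilde\gamma$ violates both inequalities in \eqref{eq:inout}. It therefore has a point inside $\Gamma_{h_1}$ and a point outside $\Gamma_{h_2}$, and (i) follows.

Along a crossing arc, the number of turns $\Theta_1$ during the rest is continuous and changes by more than $cS$. So there are $\lfloor cS/(N_*+N_0)\rfloor$ consecutive subarcs, along each of which it changes by $N_*+N_0$. Their images lie in $A$, and they are wound by \eqref{eq:wind}. As $S$ is large, this gives (ii).
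\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Since $c_1$ and $C_1$ do not depend on $E$, we may choose $E$ so that
\begin{equation}\label{eq:choiceS}
m^{2+s}\ge2(C_1S)^2 .
\end{equation}
Let $d=\min\{d_1,d_2\}$ and $\Delta=d(C_1S)^{-n}$. For small $\eps$ we have $\Delta\ge e^{-1/\eps}$. Let $\tilde\omg$ denote $\omg(t_*)$ in the coordinate $X$.

For each $x_1\in[1,2]$, the vertical segment from $x_1$ to $x_1+3i$ begins inside $\Gamma_{h_1}$ and ends outside $\Gamma_{h_2}$. So it contains a crossing arc. By Lemma \ref{lem:mult}, it contains $m^n$ nonoverlapping subsegments whose images lie in $A'$ at the start of every rest and are wound at $t=0$. A wound arc meets both $A_+$ and $A_-$. Hence each subsegment contains points $P_\pm$ which were in $A_\pm$ at $t=0$. By \eqref{eq:lip}, the discs $B(P_\pm,\Delta)$ come from the $d_1$-neighborhoods of $A_\pm$. Therefore
\begin{equation*}
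\tilde\omg=\eps^4\ \mbox{ on }B(P_+,\Delta),\qquad\tilde\omg=0\ \mbox{ on }B(P_-,\Delta).
\end{equation*}
In particular, between $P_+$ and $P_-$ the subsegment contains two intervals of length $\Delta$ on which $\tilde\omg$ takes these two values. At least half of the subsegments have length at most $6m^{-n}$. Summing over these and integrating in $x_1$, we find
\begin{equation*}
\int_{|y|\le6m^{-n}}\int_{[1,2]\times[0,3]}|\tilde\omg(X+iy)-\tilde\omg(X)|\,dX\,dy\ge\tfrac12\eps^4m^n\Delta^2 .
\end{equation*}
So the inner integral is at least $\eps^4(m^n\Delta)^2/24$ for some $|y|\le6m^{-n}$. Since $|a(t_*)|$ is comparable to $1$, \eqref{eq:choiceS} gives
\begin{equation*}
[\omg(t_*)]_s\ge c\,\eps^4m^{sn}(m^n\Delta)^2\ge c\,d^2\eps^4\,2^n .
\end{equation*}
As $n$ is comparable to $\eps^{-1/4}$, the theorem follows.
\end{proof}

\section{The infinite time case}\label{sec:infinite}

\subsection{An expanding spiral}

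Three vortices of circulation $2\pi$ at the points $e^{2\pi ik/3}y$ generate at $x$ the velocity
\begin{equation*}
H(x,y)=\frac{3i\bar x^2}{\bar x^3-\bar y^3}.
\end{equation*}
It vanishes to second order at $x=0$, which leaves room for a much weaker system there. Consider two such triangles, with vertices $t^\kappa Z_1$ and $t^\kappa Z_2$ and circulations $2\pi g_1$ and $2\pi g_2$, where $\Re\kappa=\frac12$. They solve the point vortex system if $\mathcal F=(\mathcal F_1,\mathcal F_2)$ vanishes, where
\begin{equation*}
\mathcal F_a(Z,g)=\frac{ig_a}{\bar Z_a}+g_{3-a}H(Z_a,Z_{3-a})-\kappa Z_a,\qquad a=1,2 .
\end{equation*}
Self-similar motions of two rings are classical (see \cite{Koi}). We need a nondegenerate one.

\begin{lemma}\label{lem:spiral}
There are $\kappa$ with $\Re\kappa=\frac12$ and a zero $(Z^*,g^*)\in\bbC^2\times\bbR^2$ of $\mathcal F$, with $0<|Z_1^*|<|Z_2^*|$ and $g_2^*<0<g_1^*$, at which the differential of $\mathcal F$ in $(Z,g)$ is onto.
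\end{lemma}

\begin{proof}
Let $w=(\bar Z_2/\bar Z_1)^3$ and $P=1/(1-w)$. We may replace $\mathcal F$ by the pair
\begin{align*}
\Phi_1&=\bar Z_1\mathcal F_1=i(g_1+3g_2P)-\kappa|Z_1|^2,\\
\Phi_0&=g_1\bar Z_1\mathcal F_1+g_2\bar Z_2\mathcal F_2=i(g_1^2+g_2^2+3g_1g_2)-\kappa(g_1|Z_1|^2+g_2|Z_2|^2).
\end{align*}
Let $\varphi=(1+\sqrt5)/2$, $g^*=(\varphi^2,-1)$ and $Z_2^*=i\varphi Z_1^*$. Then $\Phi_0=0$, $w=i\varphi^3$ and $\Im P>0$. With $Z_1^*=(6\Im P)^{1/2}$ and $\kappa=i(\varphi^2-3P)/|Z_1^*|^2$, we get $\Phi_1=0$ and $\Re\kappa=\frac12$.

The derivatives of $\Phi_0$ in $|Z_2|$ and in $g_1$ are $2\kappa|Z_2^*|$ and $i\sqrt5-\kappa|Z_1^*|^2$, and they span $\bbC$ over $\bbR$. Dilating $Z$, or rotating $Z_2$ alone, keeps $\Phi_0=0$. These two variations change $\Phi_1$ by nonzero real multiples of $i(\varphi^2-3P)$ and $iP^2$. The ratio of these numbers is $\varphi^2(1-w)^2-3(1-w)$, whose imaginary part $\varphi^3(3-2\varphi^2)$ is not zero. Hence the differential is onto.
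\end{proof}

Let $\mathcal L$ be the real differential of $\mathcal F$ in $Z$ at $(Z^*,g^*)$. Fix $\beta\in(0,\frac1{20})$ such that no eigenvalue of $\mathcal L$ has real part $-\beta$. Let $\Pi_+$ and $\Pi_-$ be the spectral projections for real parts above and below $-\beta$. For some $c>0$ and all $\tau\ge0$,
\begin{equation}\label{eq:dich}
|e^{-\tau\mathcal L}\Pi_+|\le Ce^{(\beta-c)\tau},\qquad|e^{\tau\mathcal L}\Pi_-|\le Ce^{-(\beta+c)\tau}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:infinite}}

We use a large constant $\alpha\ge5$, a small constant $\eta>0$, and a sequence $\eps_n$ with $\eps_1$ small depending on both. Set
\begin{equation*}
\ell_n=\eps_n^\alpha,\qquad r_n=\ell_n^4,\qquad T_n=r_n^{-2n},\qquad\lambda_n=r_nT_n^{-1/2}.
\end{equation*}
We choose $\eps_n$ inductively, so small that $\eps_n\le r_{n-1}$ for $n\ge2$, that Theorem \ref{thm:finite} with $s=1/n$ and $\eps=\eps_n$ provides a function $f_n$, and that
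\begin{equation}\label{eq:epsn}
\eps_n\lambda_n^2\exp(c_{1/n}\eps_n^{-1/4})\ge\exp(n\Lambda(T_n)).
\end{equation}
This is possible because, for fixed $n$, both $\lambda_n$ and $T_n$ are powers of $\eps_n$. The $n$-th generation of vortices will have size $d_n$ and logarithmic time $\tau_n$, where
\begin{equation*}
d_n(t)=\lambda_n(t+T_n)^{1/2},\qquad\tau_n(t)=\log(1+t/T_n).
\end{equation*}
For $j\ne n$, put $\mu_{jn}=\lambda_j/\lambda_n$ and $\varrho_{jn}=\min\{r_j/r_n,r_n/r_j\}$. We record that
\begin{equation}\label{eq:ratios}
\frac{\lambda_n}{\lambda_j}\le\frac{d_n}{d_j}\le\varrho_{jn}\quad\mbox{for }j<n,\qquad\sum_{j\ne n}\varrho_{jn}\le4\ell_n^3 .
\end{equation}
We first construct solutions with $N$ generations. The constants below do not depend on $N$, $n$, $\eta$ or the sequence $\eps_n$. We write $\delta_0=\ell_1^{1/8}$.

There are $(Z_n,g_n)\in\bbC^2\times\bbR^2$, $1\le n\le N$, within $\delta_0$ of $(Z^*,g^*)$, such that
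\begin{equation}\label{eq:stat}
\mathcal F_a(Z_n,g_n)+\sum_{j\ne n}\sum_{b=1,2}g_{j,b}\,\mu_{jn}^2H(Z_{n,a},\mu_{jn}Z_{j,b})=0,\qquad a=1,2 .
\end{equation}
Indeed, the $j$-th term is $O(\min\{\mu_{jn}^2,\mu_{jn}^{-1}\})$, so the sum is $O(\ell_n^3)$ by \eqref{eq:ratios}. By Lemma \ref{lem:spiral}, $\mathcal F$ has a Lipschitz right inverse near $0$. Applying it turns \eqref{eq:stat} into a fixed point problem on a product of closed balls, and Brouwer's theorem gives a solution.

Let $p_n$, $1\le n\le N$, be parameters in the range of $\Pi_+$ with $|p_n|\le\eta/2$. We define $\omg_{n,a}(0)$ by shrinking $f_n$ by the factor $r_n\ell_n$, multiplying it by a constant so that its integral is $2\pi g_{n,a}\lambda_n^2$, and translating its center of mass to $\lambda_nT_n^\kappa(Z_{n,a}+p_{n,a})$. Let $\omg_0^N$ be the sum of these $2N$ functions and of their rotations by $\pm2\pi/3$. Its solution $\omg^N$ is threefold symmetric and is the sum of $6N$ transported \emph{clusters}. Let $z_{n,a}$ and $R_{n,a}$ be the center of mass and the radius of $\omg_{n,a}(t)$. We define $\xi_n\in\bbC^2$ by
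\begin{equation*}
z_{n,a}(t)=\lambda_n(t+T_n)^\kappa(Z_{n,a}+\xi_{n,a}).
\end{equation*}
Our aim is to choose the $p_n$ so that, for all $n\le N$ and $a=1,2$, the bounds
\begin{equation}\label{eq:boot}
|\xi_n|\le\eta e^{-\beta\tau_n},\qquad R_{n,a}\le\ell_n^{1/8}e^{-\tau_n/20}d_n
\end{equation}
hold for all time. They hold strictly at $t=0$. In the next three lemmas we assume them on an interval $[0,T]$ and work on that interval.

Fix $c_0>0$ such that the discs of radius $2c_0$ about $0$ and the six points $e^{2\pi ik/3}Z_a^*$ are disjoint. Let $B_{n,a}(t)=\lambda_n(t+T_n)^\kappa B(Z_a^*,c_0)$. For small $\eta$ and $\delta_0$, this disc contains $B(z_{n,a},R_{n,a})$. Let $u_j$ be the velocity generated by the six clusters of generation $j$.

\begin{lemma}\label{lem:fields}
Let $m_{jn}=\lambda_j^2d_n^2/d_j^3$ for $j<n$, and $m_{jn}=\lambda_j^2/d_n$ for $j>n$. On $B_{n,a}(t)$, for $j\ne n$ and $k=0,1,2$,
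\begin{equation*}
|\nb^ku_j|\le Cm_{jn}d_n^{-k},\qquad|\rd_t\nb u_j|\le C\varrho_{jn}t^{-2}.
\end{equation*}
Moreover, $m_{jn}\le\varrho_{jn}d_n/t$ and $\int_0^{T_n}m_{jn}\,dt\le C\varrho_{jn}r_n$.
\end{lemma}

\begin{proof}
The last two claims follow from \eqref{eq:ratios} and $\lambda_j^2=d_j^2/(t+T_j)$, together with $\int_0^\infty\lambda_j^2d_j^{-3}dt=2/r_j$. By symmetry, $u_j(x)=\frac1{2\pi}\sum_b\int H(x,y)\omg_{j,b}(y)\,dy$. For $k,l\le2$,
\begin{equation*}
|\nb_x^k\nb_y^lH|\le C|x|^{2-k}|y|^{-3-l}\ \mbox{ if }2|x|\le|y|,\qquad|\nb_x^k\nb_y^lH|\le C|x|^{-1-k-l}\ \mbox{ if }2|y|\le|x| .
\end{equation*}
This gives the first claim. In particular, the total velocity that a cluster of generation $j$ receives from all other clusters is at most $Cd_j/t$. We apply \eqref{eq:dt} to the function $\nb_xH(x,\cdot)$ and get
\begin{equation*}
|\rd_t\nb u_j|\le C\Big(\frac{\lambda_j^4d_n}{d_j^5}+\frac{\lambda_j^2d_n}{t\,d_j^3}\Big)\ \mbox{ for }j<n,\qquad|\rd_t\nb u_j|\le C\Big(\frac{\lambda_j^4}{d_n^4}+\frac{\lambda_j^2d_j}{t\,d_n^3}\Big)\ \mbox{ for }j>n .
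\end{equation*}
Both expressions are at most $C\varrho_{jn}t^{-2}$.
\end{proof}

\begin{lemma}\label{lem:radius}
If $\alpha$ is a large enough absolute constant, then $R_{n,a}\le C\ell_n^{1/7}e^{-\tau_n/20}d_n$.
\end{lemma}

\begin{proof}
We measure length in units of $r_n$ and time in units of $T_n$, and drop the index $n$ from $\eps_n$ and $\ell_n$. Then the cluster has mass $2\pi g_{n,a}$ and $M\le C(\ell\eps)^{-2}$, and \eqref{eq:boot} reads $R\le\ell^{1/8}(1+t)^{9/20}$.

Fix a smooth cutoff $\theta(t)$, equal to $0$ for $t\le\frac12$ and to $1$ for $t\ge1$. Let $\nb^\perp V$ be the velocity of the other five clusters of generation $n$ plus $\theta\sum_{j\ne n}u_j$, and let $e=(1-\theta)\sum_{j\ne n}u_j$. By Lemma \ref{lem:fields}, $|e|\le\iota$ on all six clusters, where $\iota$ is supported in $[0,1]$ and $\int\iota\le C\ell^3$. By Lemma \ref{lem:fields} and \eqref{eq:dt}, we may take
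\begin{equation*}
\sigma=C(1+t)^{-1},\qquad\nu=C(1+t)^{-2}+C\iota .
\end{equation*}
The first two quantities in \eqref{eq:H} are $O(\ell^{1/4})$, so Lemma \ref{lem:conf} applies with $r_0=10\ell$.

The bounds on $M$ and $R(0)$ give $D(0)\le\log(1/\eps)+C$. By part (a), $D(t)\le\log(1/\eps)+C$ as well. Taking $r=\ell^{1/2}$ and recalling $\ell=\eps^\alpha$, we get for small $\eps$
\begin{equation*}
J_1^2\le2\ell+\frac{10}\alpha J_2 .
\end{equation*}
Part (b) yields $J_2\le C\alpha\ell(1+t)^{C/\alpha}$, with $C$ independent of $\alpha$. We now fix $\alpha$ so that $C/\alpha\le\frac12$. Since $J_1^2\le J_2$, part (c) applies with $\ell\le L\le C\ell^{1/6}(1+t)^{5/12}$ and $M^{1/2}/L\le C\ell^{-3}$. The choice $p=300$ gives
\begin{equation*}
R\le C\ell^{\frac16-\frac1{50}}(1+t)^{\frac5{12}+\frac1{150}}\le C\ell^{1/7}(1+t)^{9/20}.\qedhere
\end{equation*}
\end{proof}

\begin{lemma}\label{lem:centers}
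Regard $\xi_n$ as a function of $\tau=\tau_n$, and let $\mathcal N_n=d\xi_n/d\tau-\mathcal L\xi_n$. Then
\begin{equation}\label{eq:nonlin}
|\mathcal N_n(\tau)|\le C(\eta^2+\delta_0)e^{-\beta\tau}+k_n(\tau),
\end{equation}
where $k_n\ge0$ is independent of $T$ and of the parameters $p_j$, is supported in $[0,\log2]$, and has integral at most $C\delta_0$.
\end{lemma}

\begin{proof}
Since $1-\kappa=\bar\kappa$,
\begin{equation*}
\frac{d\xi_{n,a}}{d\tau}=\lambda_n^{-1}(t+T_n)^{\bar\kappa}\dot z_{n,a}-\kappa(Z_{n,a}+\xi_{n,a}).
\end{equation*}
Here $\dot z_{n,a}$ is the average over $\omg_{n,a}$ of the velocity of all other clusters. By \eqref{eq:boot}, generation $n$ and the last term together contribute
\begin{equation*}
\mathcal F(Z_n+\xi_n,g_n)+O(\delta_0e^{-\beta\tau})=\mathcal F(Z_n,g_n)+\mathcal L\xi_n+O\big((\eta^2+\delta_0)e^{-\beta\tau}\big).
\end{equation*}
For $t\le T_n$, the other generations contribute at most $k_n:=C(t+T_n)d_n^{-1}\sum_{j\ne n}m_{jn}$. By Lemma \ref{lem:fields}, $\int_0^{\log2}k_n\,d\tau\le C\ell_n^3$. Since $\mathcal F(Z_n,g_n)=O(\ell_n^3)$, this proves \eqref{eq:nonlin} for $t\le T_n$.

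Let now $t\ge T_n$. The cluster $\omg_{j,b}$, $j\ne n$, and its two rotations contribute an average of
\begin{equation*}
g_{j,b}\,\mu_{jn}^2H(X,qY),\qquad q=\mu_{jn}\Big(\frac{t+T_j}{t+T_n}\Big)^\kappa,
\end{equation*}
over points with $|X-Z_{n,a}|\le2\eta e^{-\beta\tau}$ and $|Y-Z_{j,b}|\le2\eta e^{-\beta\tau_j}$. In view of \eqref{eq:ratios}, it suffices to show that this differs from the corresponding term of \eqref{eq:stat} by $O(\varrho_{jn}e^{-\beta\tau})$.

\medskip\noindent Case (i): $j<n$. The function $(X,Y')\mapsto\mu_{jn}^2H(X,\mu_{jn}Y')$ has Lipschitz constant at most $C/\mu_{jn}\le C\varrho_{jn}$ where $|X|$ and $|Y'|$ are comparable to $1$. We take $Y'=qY/\mu_{jn}$ and use $|q/\mu_{jn}-1|\le Ce^{-\tau}$ and $\tau_j\ge\tau$.

\medskip\noindent Case (ii): $j>n$. Now $|q|=d_j/d_n$ is small, so the difference is at most $C\mu_{jn}^2(|X-Z_{n,a}|+|qY-\mu_{jn}Z_{j,b}|)$. This is at most $C\mu_{jn}^2e^{-\beta\tau_j}$, trivially for $t\le T_j$, and because $|q/\mu_{jn}-1|\le Ce^{-\tau_j}$ for $t\ge T_j$. Finally, $e^{\tau-\tau_j}\le T_j/T_n$ and $\mu_{jn}^2T_j/T_n=\varrho_{jn}^2$.
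\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:infinite}]
We begin with the choice of $p=(p_1,\dots,p_N)$. For every $p$ the solution is global, so $\mathcal N_n(\tau)$ is defined for all $\tau\ge0$ and is continuous in $(p,\tau)$. Let $\widetilde{\mathcal N}_n(\tau)$ be its projection onto the closed ball about $0$ whose radius is the right side of \eqref{eq:nonlin}. Consider the map
\begin{equation*}
p\mapsto\Big(-\int_0^\infty e^{-\tau\mathcal L}\Pi_+\widetilde{\mathcal N}_n(\tau)\,d\tau\Big)_{1\le n\le N}.
\end{equation*}
By \eqref{eq:dich} and dominated convergence it is continuous, and each component is bounded by $C(\eta^2+\delta_0)$. This is at most $\eta/2$ if we fix $\eta$ small and then $\eps_1$ small. Brouwer's theorem gives a fixed point. For this $p$, as long as \eqref{eq:boot} holds, we have $\mathcal N_n=\widetilde{\mathcal N}_n$ and hence
\begin{equation*}
\xi_n(\tau)=\int_0^\tau e^{(\tau-\tau')\mathcal L}\Pi_-\widetilde{\mathcal N}_n\,d\tau'-\int_\tau^\infty e^{(\tau-\tau')\mathcal L}\Pi_+\widetilde{\mathcal N}_n\,d\tau' .
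\end{equation*}
Thus $|\xi_n|\le C(\eta^2+\delta_0)e^{-\beta\tau}\le\frac\eta2e^{-\beta\tau}$. Together with Lemma \ref{lem:radius}, this improves each of the finitely many bounds in \eqref{eq:boot}. So they hold for all $t\ge0$.

Next we apply Theorem \ref{thm:finite} to the positive cluster $\omg_{n,1}$. We use the units of Lemma \ref{lem:radius}, and let $v$ be the velocity of all other clusters. By Lemma \ref{lem:fields},
\begin{equation*}
\int_0^t\nrm{v}_{C^1(B_{n,1})}\le C(t+\ell_n^3),\qquad t\le1 .
\end{equation*}
Translate, and rescale length by $\ell_n$ and time by $\ell_n^2\int f_n/(2\pi g_{n,1})$. Then the cluster solves the equation of Theorem \ref{thm:finite} with datum $f_n$, and $e$ is the rescaling of $v$. The time interval of that theorem corresponds to $t\le C\ell_n^2\eps_n^{-1/4}\le1$. During this time, the disc corresponding to $B(0,1/\eps_n)$ lies in $B_{n,1}$. Since $\alpha\ge5$,
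\begin{equation*}
\int_0^{\eps_n^{-1/4}}\nrm e_{C^1(B(0,1/\eps_n))}\le C\ell_n^{-1}\big(\ell_n^2\eps_n^{-1/4}+\ell_n^3\big)\le\eps_n^4 ,
\end{equation*}
and the theorem applies. In these variables the other clusters are at distance at least $c/\ell_n$, so they do not affect the lower bound. Returning to the original variables multiplies the amplitude by at least $cT_n^{-1}\ell_n^{-2}$ and areas by $(r_n\ell_n)^2$, and it shortens the shift $h$. By \eqref{eq:epsn}, there is $t_n^N\le T_n$ with
\begin{equation}\label{eq:final}
[\omg^N(t_n^N)]_{1/n}\ge c\lambda_n^2\exp(c_{1/n}\eps_n^{-1/4})\ge\exp(n\Lambda(T_n)),\qquad n\le N .
\end{equation}

It remains to let $N\to\infty$. The data $\omg_0^N$ are supported in a fixed disc. Since $\ell_n\eps_n\ge r_n^{1/2}$, generation $n$ has $C^k$ norm at most
\begin{equation*}
C_kT_n^{-1}(\ell_n\eps_n)^{-2}(r_n\ell_n\eps_n)^{-k}\le C_kr_n^{2n-1-3k/2}
\end{equation*}
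at $t=0$, and this is summable in $n$ for each $k$. Along a subsequence, $\omg_0^N$ converges in every $C^k$ to some $\omg_0\in C_c^\infty(\bbR^2)$, and $t_n^N\to t_n\le T_n$ for each $n$. The solutions converge in $C^1$ on bounded time intervals, so \eqref{eq:final} passes to the limit. Hence
\begin{equation*}
[\omg(t_n)]_s\ge[\omg(t_n)]_{1/n}\ge\exp(n\Lambda(t_n))\quad\mbox{for all}\quad n\ge1/s .
\end{equation*}
Finally $t_n\to\infty$, because $[\omg(t)]_1\le\pi\nrm{\nb\omg(t)}_{L^\infty}$ is bounded on bounded time intervals.
\end{proof}

\end{document}
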